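# SBV-like regularity for conservation laws in any space dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bianchini and Yu proved that, in one space dimension, the nonlinear part of the derivative of a BV entropy solution has no Cantor part outside countably many times. We prove this for scalar laws in every dimension, with any $C^2$ flux and with source terms: the measure $\operatorname{div} f'(u(t))$ has no Cantor part outside countably many times. The space-time statement holds for every BV distributional solution, with no entropy condition. An example shows that the divergence cannot be replaced by the full derivative. For strictly hyperbolic systems on the line, we extend the space-time conclusion of Bianchini and Yu to nonlinearity of every order.

## 1. Introduction

The derivative of a BV function splits as $Da=\nabla a\,dx+D^ca+D^ja$ into absolutely continuous, Cantor and jump parts. The function is in SBV if $D^ca=0$.

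### Known results

Ambrosio and De Lellis [AD] proved that entropy solutions of $u_t+f(u)_x=0$ with $f''>0$ are locally SBV outside countably many times. Robyr [R] extended this to balance laws with inflection points, and Bianchini and Caravenna [BC] to genuinely nonlinear systems.

Bianchini and Yu [BY] removed the nonlinearity assumption. Consider a vanishing viscosity solution with small variation of a strictly hyperbolic system, with eigenvalues $\lambda_i$ and dual eigenvectors $r_i,l_i$. They proved that
$$(\nabla\lambda_i\cdot r_i)(u(t))\;l_i(u(t))\cdot D^cu(t)=0\quad\text{outside countably many }t. \tag{1.1}$$
For a scalar law with $C^2$ flux and BV data, their result is that $f'(u(t))\in SBV_{\rm loc}(\mathbb R)$ outside countably many times.

There have been two main extensions.

- Marconi [M] treated scalar laws with smooth flux and bounded data, at the times when $f'(u(t))\in BV_{\rm loc}$.
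- Ancona, Caravenna and Marson [ACM1, ACM2] added source terms. They also obtained SBV regularity outside countably many times for $N\times N$ systems in which every field is nondegenerate of order at most $N+1$.

All these results concern **entropy solutions in one space dimension**. The multidimensional results known to me [BDR, BT] concern convex Hamilton–Jacobi equations, which are not equivalent to scalar conservation laws when $d\ge2$.

### New results

Let $d\ge1$ and $f\in C^2(\mathbb R;\mathbb R^d)$, and consider
$$\partial_tu+\operatorname{div}f(u)=g. \tag{1.2}$$

**Theorem 1 (all dimensions).** Let $u_0\in L^\infty\cap BV_{\rm loc}(\mathbb R^d)$, and let $g\in L^\infty(0,T;BV_{\rm loc}(\mathbb R^d))$ be bounded. Let $u\in C([0,T];L^1_{\rm loc})$ be the entropy solution of (1.2) with datum $u_0$. Then, for all $t$ outside a countable set, $\operatorname{div}f'(u(t))$ has no Cantor part:
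$$f''(u(t))\cdot D^cu(t)=0.$$

The case $d=1$, $g=0$ is the scalar theorem of [BY]. Theorem 1 also applies to each component of a bounded $L^\infty_tBV_x$ entropy solution of a weakly coupled system $\partial_tu_i+\operatorname{div}f_i(u_i)=G_i(t,x,u)$, with $G$ bounded and Lipschitz, in any dimension.

**Theorem 2 (no entropy condition).** Let $\Omega\subset\mathbb R^{1+d}$ be open. Let $u\in BV_{\rm loc}\cap L^\infty_{\rm loc}(\Omega)$ be any distributional solution of (1.2), where $g\in L^1_{\rm loc}$ and $D_xg$ is a Radon measure. Then $f''(u)\cdot D_x^cu=0$ in $\Omega$. In particular:

1. If $d=1$, then $f'(u)\in SBV_{\rm loc}(\Omega)$.
2. Every planar $BV_{\rm loc}$ vector field $m$ with $|m|=1$ and $\operatorname{div}m=0$ is in $SBV_{\rm loc}$.

As I recall, item 2 was posed as a question by Ignat; see the survey [I] for this class of fields.

**Theorem 3 (sharpness).** Let $d=2$, $f(u)=(u^2/2,u^3/6)$ and $g=0$. There is a bounded continuous entropy solution on $[0,\frac14]\times\mathbb R^2$, with $BV_{\rm loc}$ datum, such that $f'''(u(t))\cdot D^cu(t)\ne0$ for every $t\in[0,\frac14]$. Thus neither $u(t)$ nor $f'(u(t))$ is in $SBV_{\rm loc}$, although $f''$ and $f'''$ are everywhere linearly independent.

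On the line, in contrast, nonlinearity of every order removes the Cantor part, also for systems. Put $\pi_i^k=(r_i\cdot\nabla)^k\lambda_i$.

**Theorem 4 (systems).** Let $u$ be a vanishing viscosity solution with small variation of a strictly hyperbolic system $u_t+f(u)_x=0$ with smooth flux. Then, on $(0,\infty)\times\mathbb R$,
$$\pi_i^k(u)\;l_i(u)\cdot D_x^cu=0\qquad\text{for all }i\text{ and all }k\ge1.$$
If $f$ is real analytic, then all such solutions are $SBV_{\rm loc}$ in space-time if and only if no $\lambda_i$ is constant on a nontrivial arc of an integral curve of $r_i$.

Theorem 4 is a short consequence of (1.1) and Alberti's rank-one theorem. Unlike the nondegenerate case of [ACM1], it needs no bound on the order and no hypothesis on the other fields. For $k\ge2$ it gives a null set of exceptional times, and I do not claim that this set is countable.

The proofs of Theorems 1 and 2 use none of the one-dimensional results. Those results localize to regions where the flux is convex. For $d\geq 2$ convexity depends on the direction of the wave, so this is not possible.

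We prove Theorem 2 by truncating difference quotients. For Theorem 1, an Oleinik-type estimate excludes the expansive Cantor part. For the compressive part we construct two monotone functions of time whose difference measures it. By Theorem 2 they agree almost everywhere, hence outside a countable set.

The use of monotone quantities goes back to [AD]. We also borrow sup-convolutions from viscosity solution theory, maxima of entropy subsolutions as in [S], and finite-difference energies as in [G].

## 2. Preliminaries

Write $F(v)=(v,f(v))$ and let $\operatorname{Div}$ be the space-time divergence. Let $\tilde Da=\nabla a\,dx+D^ca$ be the diffuse derivative and $J_a$ the jump set. A BV function multiplying a diffuse derivative is always identified with its approximate limit. If $H$ is positively 1-homogeneous and $\mu=\nu|\mu|$ is a vector measure, then $H(\mu)=H(\nu)|\mu|$.

We use the BV chain rule [AFP, 3.96, 3.99] and the following standard facts.

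**Locality** [AFP, 3.92–3.93]. Diffuse derivatives do not charge the approximate discontinuity set of any BV function, and $\tilde Da=\tilde Db$ on $\{a=b\}$.

**Slicing** [AFP, 3.107–3.108]. Each of the three parts of $y\cdot Da$ is the integral of the corresponding part on lines parallel to $y$. On almost every such line, the one-sided limits agree with the approximate limits or traces of $a$.

Put $\delta_ha=a(\cdot+hy)-a$, so that $\|\delta_ha\|_1\le h|y|\,|Da|(\mathbb R^d)$. Along any sequence $h\downarrow0$:

- **(D1)** $\delta_ha/h\to y\cdot\nabla a$ almost everywhere.
- **(D2)** $\delta_ha/h\to\pm\infty$ at $(y\cdot D^ca)^\pm$-almost every point.
- **(D3)** If $a$ is bounded and $G(r)=r^2$ or $G(r)=\min(r,k)$, then
$$h^{-1}G(|\delta_ha|)\rightharpoonup G'(0)|y\cdot\tilde Da|+G(|a^+-a^-|)\,|y\cdot n|\,\mathcal H^{d-1}\llcorner J_a .$$

By slicing these are one-dimensional statements. The first two are the differentiation theorem for measures. For the third, each of the finitely many jumps larger than $\delta$ contributes $G(|a^+-a^-|)$, and the increments not crossing them are at most $2\delta$ for small $h$.

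We also use Kruzhkov's theory [K]: comparison, finite propagation speed, and the estimate
$$\|u(t)-z(t)\|_1\le\|u(s)-z(s)\|_1+\int_s^t\|g-\bar g\|_1\,d\tau$$
for entropy solutions $u,z$ with sources $g,\bar g$. In Theorem 1 we may therefore assume that $u_0$, $g$ and $u$ have compact support in $x$. Then $u$ is BV in space-time, and $|Du(t)|(\mathbb R^d)-Ct$ is nonincreasing.

For a bounded function $Z$ and a Radon measure $\sigma\ge0$, define
$$Z\in\mathrm{Sub}(g,\sigma)\iff \operatorname{Div}F(Z\vee v)\le g1_{\{Z>v\}}+\sigma\quad\text{for all }v\in\mathbb R,$$
$$Z\in\mathrm{Super}(g,\sigma)\iff \operatorname{Div}F(Z\wedge v)\ge g1_{\{Z<v\}}-\sigma\quad\text{for all }v\in\mathbb R.$$
An entropy solution with source $\bar g$ belongs to both classes if $\sigma\ge|\bar g-g|$.

On a jump set with normal $n=(n_t,n_x)$ we always write
$$q(v)=F(v)\cdot n.$$
Let $\sigma_J$ be the density of $\sigma$ with respect to $\mathcal H^d$ on that set. For BV functions, the two definitions imply, respectively,
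$$q(Z^+\vee v)-q(Z^-\vee v)\le\sigma_J,\qquad q(Z^+\wedge v)-q(Z^-\wedge v)\ge-\sigma_J. \tag{2.1}$$
By continuity in $v$, these hold $\mathcal H^d$-a.e. for all $v$ simultaneously.

**Lemma 5.**

(a) If $\sigma\in L^1_{\rm loc}$, then $\mathrm{Sub}(g,\sigma)$ contains the supremum of any uniformly bounded sequence of its BV elements. The same holds for infima in $\mathrm{Super}(g,\sigma)$.

(b) If $Z\in\mathrm{Sub}(g,\sigma)$ and $W\in\mathrm{Super}(g,\sigma')$ are locally BV, then
$$\operatorname{Div}[F(Z\vee W)-F(W)]\le\sigma+\sigma'.$$

*Proof.* (a) Let $Z,W$ be BV elements of $\mathrm{Sub}(g,\sigma)$. Off their jump sets, locality shows that $\operatorname{Div}F(Z\vee W\vee v)$ vanishes on $\{Z\vee W\le v\}$. Elsewhere it equals $\operatorname{Div}F(Z)$ or $\operatorname{Div}F(W)$, and both are at most $g+\sigma$. On the jump sets, (2.1) gives
$$q(Z^+\vee W^+\vee v)\le q(Z^-\vee W^+\vee v)\le q(Z^-\vee W^-\vee v).$$
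Hence $Z\vee W\in \mathrm{Sub}(g,\sigma)$. The defining inequality passes to increasing limits. Infima are symmetric.

(b) Off the jump sets, the measure equals $1_{\{Z>W\}}(\operatorname{Div}F(Z)-\operatorname{Div}F(W))$. On them, use $q(a\vee b)-q(b)=q(a)-q(a\wedge b)$, change one variable at a time, and apply (2.1). ∎

## 3. Proof of Theorem 2

The statement is local, so assume that $u$ is bounded and BV. Write $D^c_xu=\nu|D^c_xu|$. By Fubini's theorem there is a unit vector $e\in\mathbb R^d$ with $e\cdot\nu\ne0$ at $|D^c_xu|$-a.e. point. Fix $M>0$ and, for small $h>0$, put
$$k=Mh,\qquad u_h=u(t,x+he),\qquad Z=u\vee\big(u_h\wedge(u+k)\big),\qquad X=\frac{F(Z)-F(u)}k .$$
Define $g_h$ by the same translation. By locality, the diffuse part of $\operatorname{Div}X$ is
$$1_{\{0<u_h-u\le k\}}\frac{g_h-g}{k}+1_{\{u_h-u>k\}}\frac{f'(u+k)-f'(u)}k\cdot\tilde D_xu. \tag{3.1}$$

We claim that the jump part is bounded in absolute value by
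$$C(|D^ju|+|D^ju_h|), \tag{3.2}$$
with $C$ independent of $h$ and $M$. Its density is $k^{-1}[\Lambda(u^+,u_h^+)-\Lambda(u^-,u_h^-)]$, where
$$\Lambda(a,b)=q\big(a\vee(b\wedge(a+k))\big)-q(a).$$
The partial derivatives of $\Lambda$ are
$$\partial_b\Lambda=q'(b)1_{\{a<b<a+k\}},\qquad 
\partial_a\Lambda=-q'(a)1_{\{b-k<a<b\}}+\big(q'(a+k)-q'(a)\big)1_{\{a<b-k\}}.$$
The Rankine–Hugoniot condition says $q(u^+)=q(u^-)$. If $u^+\neq u^-$, Rolle's theorem gives $|q'|\le C|u^+-u^-|$ between these values. The same holds for $u_h$. Changing one variable at a time, the increment of $\Lambda$ is therefore at most $Ck(|u^+-u^-|+|u_h^+-u_h^-|)$. This proves (3.2).

Test $\operatorname{Div}X$ against $\varphi\in C_c^1(\Omega)$. On $\operatorname{supp}\varphi$, each of the following is at most $C_\varphi/M$:

- the $L^1$ norm of $X$, since $|X|\le C|u_h-u|/k$;
- the $L^1$ norm of $(g_h-g)/k$;
- the Lebesgue measure of $\{u_h-u>k\}$.

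Since $\nabla u\in L^1$, the absolutely continuous part of (3.1) tends to zero in $L^1(\operatorname{supp}\varphi)$ as $M\to\infty$, uniformly for small $h$.

For fixed $M$, (D2) shows that the Cantor part of (3.1) converges to $1_{\{e\cdot\nu>0\}}f''(u)\cdot D^c_xu$ as $h\to0$. Letting $h\to0$ and then $M\to\infty$, we obtain
$$\Big|\int_{\{e\cdot\nu>0\}}\varphi\,f''(u)\cdot dD^c_xu\Big|\le 2C\int|\varphi|\,d|D^ju|.$$
Cantor and jump parts are mutually singular, so the measure on the left vanishes. Replacing $e$ by $-e$ gives $f''(u)\cdot D^c_xu=0$.

Item 1 follows because $D_t^cu=-f'(u)D_x^cu$.

For item 2, write locally $m=(\cos u,\sin u)$ with $u\in BV\cap L^\infty$, by the lifting theorem of [DI]. Then $u$ is a stationary solution of (1.2) with $f=(\cos,\sin)$ and $g=0$. The equation gives $f'(u)\cdot D^cu=0$, and we have just proved $f''(u)\cdot D^cu=0$. Hence $D^cu=0$ and $D^cm=0$. ∎

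## 4. Theorem 1: the expansive part

For a unit vector $e$ and $0<\kappa<1$, put
$$\Sigma=\Sigma(e,\kappa)=\{\xi:|\xi|\le1,\ \xi\cdot e\ge\kappa\}.$$

**Proposition 6.** If $t\mapsto|Du(t)|(\mathbb R^d)$ is continuous at $t_0\in(0,T)$, then $f''(u(t_0))\cdot D^cu(t_0)\le0$.

The hypothesis fails at only countably many times.

*Proof.* Fix $e$, $\kappa$, a number $\lambda>0$ and a bounded open interval $I$ such that
$$f''(v)\cdot\xi\ge\lambda\qquad(v\in\bar I,\ \xi\in\Sigma). \tag{4.1}$$
The constants below do not depend on $e$. Let $I_0$ be the open middle third of $I$, let $\Theta'=1_{I_0}$, and define nonnegative measures
$$\mathcal B_t=|Du(t)|-e\cdot D\Theta(u(t)),\qquad \mathcal B=dt\otimes\mathcal B_t.$$
Write $D_xu=\nu|D_xu|$. Let $G$ be the set of approximate continuity points where $u\in I_0$ and $\nu\in\Sigma$. We claim that
$$|D_xu|\llcorner G^c\le C\mathcal B. \tag{4.2}$$

The density of $\mathcal B$ with respect to $|D_xu|$ is $1-\vartheta\,e\cdot\nu$. Here $\vartheta=1_{I_0}(u)$ at diffuse points, and at jumps $\vartheta$ is the fraction of the jump interval lying in $I_0$. So (4.2) only needs checking at jumps with $\nu\in\Sigma$.

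Orient such a jump so that $u^-<u^+$. By (4.1), $q$ is strictly convex on $\bar I$. By the entropy condition, $q\ge q(u^-)=q(u^+)$ on $[u^-,u^+]$. Thus $[u^-,u^+]\not\subset\bar I$, which forces $\vartheta\le\frac12$. This proves (4.2).

Fix $s<t_0$ and $0<k<\min(1,|I_0|)$. For a function or measure $a$, let $a^\sharp(t,x)=a(t,x-\lambda k(t-s)e)$. Put
$$W=u^\sharp+k,\qquad b_k(v)=\frac{f(v+k)-f(v)}k-\lambda ve.$$
Direct computation gives
$$\operatorname{Div}F(W\wedge(v+k))=\big[\operatorname{Div}F(u\wedge v)+k\operatorname{div}b_k(u\wedge v)\big]^\sharp .$$
On $G$ we have $b_k'(u)\cdot\nu\ge0$ by (4.1). Hence (4.2) yields
$$W\in\mathrm{Super}\big(g,\ Ck\mathcal B^\sharp+|g^\sharp-g|\big).$$

Let $h=\lambda k(t_0-s)$. We have $(u-W)^+=0$ at time $s$, and $\|(u-W)^+(t)\|_1\le Ch$ on $[s,t_0]$. Lemma 5(b), tested with $0\le\varphi\in C_c^1(\mathbb R^d)$, gives
$$\frac1h\int\varphi\,\big(u(t_0,x)-u(t_0,x-he)-k\big)^+dx\le\frac C{t_0-s}\int_{(s,t_0)\times\mathbb R^d}\varphi\,d\mathcal B^\sharp+C_\varphi(t_0-s).$$
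Let $k\to0$. The ratio $k/h$ is fixed, so lower semicontinuity gives
$$\int\varphi\,d\big(e\cdot D^cu(t_0)\big)^+\le\frac C{t_0-s}\int_s^{t_0}\!\!\int\varphi\,d\mathcal B_t\,dt+C_\varphi(t_0-s).$$
Continuity of the total variation implies $\mathcal B_t\rightharpoonup\mathcal B_{t_0}$ as $t\to t_0$. Letting $s\uparrow t_0$, we get $(e\cdot D^cu(t_0))^+\le C\mathcal B_{t_0}$. With $\nu$ now the polar of $D^cu(t_0)$, this says
$$e\cdot\nu\le C(1-e\cdot\nu)\qquad|D^cu(t_0)|\text{-a.e. on }\{u(t_0)\in I_0\}. \tag{4.3}$$

Apply (4.3) to all admissible choices with $\kappa$, $\lambda$ and the endpoints of $I$ rational, and with $e$ in a countable dense subset of the sphere. At a point where $f''(u(t_0))\cdot\nu>0$, we can fix $\kappa,\lambda,I$ so that $u(t_0)\in I_0$ and (4.1) holds for all $e$ near $\nu$. Letting $e\to\nu$ contradicts (4.3). ∎

## 5. Theorem 1: the compressive part

Now fix $e$, $\kappa$ and a bounded open interval $I$ such that
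$$f''(v)\cdot\xi<0\qquad(v\in\bar I,\ \xi\in\Sigma). \tag{5.1}$$
In this section, unsubscripted constants do not depend on the parameters $h,k,\varepsilon\in(0,1)$ or $\mathbf Y$ introduced below.

### 5.1. A nonlocal energy

A *pair* $\mathbf Y=(Y_0,Y_1)$ consists of sets $\emptyset\ne Y_1\subset Y_0\subset B_2$ with $0\in Y_0$, either both finite or both open and convex. For $i,j\in\{0,1\}$ put
$$H_i(\xi)=\sup_{y\in Y_i}y\cdot\xi,\qquad H_{ij}=(H_i+H_j)^+,$$
$$H^{\mathbf Y}=\sum_{i,j} H_{ij},\qquad \beta^{\mathbf Y}=\sum_{i,j}(-1)^{i+j}H_{ij}=2\big(\min(H_0,-H_1)\big)^+ .$$

For a bounded, compactly supported function $a$ on $\mathbb R^d$, define
$$P_i(x)=\sup_{y\in Y_i}a(x+hy),\qquad Q_i(x)=\inf_{y\in Y_i}a(x-hy),\qquad w_{ij}=(P_i-Q_j)^+ .$$
For open sets we mean essential extrema. By $L^1$-continuity of translations, these agree a.e. with the extrema over any countable dense subset.

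Let $S=(P_1,P_0)\cap(Q_0,Q_1)$, an interval depending on $x$. Up to endpoints, $1_S=\sum(-1)^{i+j}1_{(Q_j,P_i)}$. Hence its length is
$$\rho=\sum_{i,j}(-1)^{i+j}w_{ij},\qquad 0\le\rho\le w_{00}=P_0-Q_0.$$

Fix smooth functions $\theta_+,\theta_-,\zeta:\mathbb R\to[0,1]$ with bounded derivatives such that:

- $\theta_+$ is nonincreasing and positive exactly on $(-\infty,\sup I)$;
- $\theta_-$ is nondecreasing and positive exactly on $(\inf I,\infty)$;
- $\zeta$ is nonincreasing, $\zeta(0)=1$ and $\zeta(1)=0$.

Put $\theta=\theta_+\theta_-$ and
$$\phi_k(P,Q)=\theta_+(P)\,\theta_-(Q)\,\zeta\big((P-Q)/k\big).$$
Then
$$-C/k\le\partial_P\phi_k\le0\le\partial_Q\phi_k\le C/k,\qquad|\partial_P\phi_k+\partial_Q\phi_k|\le C. \tag{5.2}$$
Write $\phi=\phi_k(P_0,Q_0)$. Where $\phi>0$, we have $[Q_0,P_0]\subset I$ and $\rho\le k$. With a large constant $A$, define
$$N^{\mathbf Y}(a)=\frac1h\int\rho\phi\,dx,\qquad V^{\mathbf Y}(a)=\frac1h\int\sum_{i,j} w_{ij}\,dx,\qquad E^{\mathbf Y}=N^{\mathbf Y}+AV^{\mathbf Y}.$$

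The pair that matters is a ball together with the same ball with a cap removed. With $c=\frac{1+\kappa}2e$, let $\mathbf K=(K_0,K_1)$, where
$$K_0=\{y:|y+c|<1\},\qquad K_1=\{y\in K_0:(y+c)\cdot e<\kappa\}.$$
For unit vectors $\nu$,
$$\beta^{\mathbf K}(\nu)>0\ \text{ if }|\nu-e|<\tfrac{1-\kappa}4,\qquad\beta^{\mathbf K}(\nu)=0\ \text{ if }\nu\notin\Sigma. \tag{5.3}$$
The first claim holds because $H_0(e)=-H_1(e)=\frac{1-\kappa}2$ and the $H_i$ are 2-Lipschitz. For the second, $\nu-c\in\overline{K_1}$, so $H_1(\nu)>0$.

For two sets of values of $P_i,Q_i$, one of them primed,
$$|\rho\phi-\rho'\phi'|\le\sum|w_{ij}-w_{ij}'|+C\big(|P_0-P_0'|+|Q_0-Q_0'|\big).$$
To see this, assume $\phi\ge\phi'$ and $\phi>0$, write the difference as $\phi'(\rho-\rho')+\rho(\phi-\phi')$, and use $\rho\le k$.

Consequently, if $A$ is large and $\mathbf Y$ is a finite pair with $Y_i\subset K_i$, then
$$0\le E^{\mathbf K}(a)-E^{\mathbf Y}(a)\le2A\big(V^{\mathbf K}(a)-V^{\mathbf Y}(a)\big), \tag{5.4}$$
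$$|E^{\mathbf Y}(a)-E^{\mathbf Y}(b)|+|V^{\mathbf Y}(a)-V^{\mathbf Y}(b)|\le C_{\mathbf Y}\|a-b\|_1/h. \tag{5.5}$$
For (5.4), note that enlarging the sets increases every $w_{ij}$, and that $|P_0-P_0'|+|Q_0-Q_0'|$ is then the increase of $w_{00}$.

### 5.2. Limits of the energy

Let $\eta_r$ be a standard mollifier supported in $B_r$.

**Lemma 7.** Let $a\in BV\cap L^\infty(\mathbb R^d)$ have compact support.

(a) For every pair and every fixed $\varepsilon$,
$$\limsup_{h\to0}\frac1h\int w_{ij}[a*\eta_{\varepsilon h}]\,dx\le\int H_{ij}(Da).$$
For every $h$, the expression under the limit is at most $C\varepsilon^{-d}|Da|(\mathbb R^d)$.

For finite pairs we also have:

(b) $h^{-1}w_{ij}[a]\rightharpoonup H_{ij}(Da)$, and hence $h^{-1}\rho[a]\rightharpoonup\beta^{\mathbf Y}(Da)$.

(c) With $k=Mh$, $\displaystyle\lim_{M\to\infty}\lim_{h\to0}N^{\mathbf Y}(a)=\int\theta(a)\beta^{\mathbf Y}(\nabla a)\,dx$.

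(d) $\displaystyle\lim_{k\to0}\limsup_{h\to0}\Big|N^{\mathbf Y}(a)-\int\theta(a)\beta^{\mathbf Y}(\tilde Da)\Big|=0$.

*Proof.* (a) Write $Da=\nu|Da|$ and fix $\delta>0$. Choose a grid of cubes $R_l$ with $|Da|$-null faces, and vectors $\xi_l$, such that $\sum_l\int_{R_l}|\nu-\xi_l|\,d|Da|<\delta$.

Put $b=a*\eta_{\varepsilon h}$. For $x\in R_l$, we have throughout $\bar B_{2h}(x)$
$$\big|\nabla b-\xi_l\,(|Da|*\eta_{\varepsilon h})\big|\le r_h(x):=C(\varepsilon h)^{-d}\int_{B_{3h}(x)}|\nu-\xi_l|\,d|Da|.$$
By Fubini's theorem, $\limsup_h\int r_h\le C\varepsilon^{-d}\delta$.

Let $y_i$ maximize $y\cdot\xi_l$ on $\overline{Y_i}$. For $y\in Y_i$ we have $(y-y_i)\cdot\xi_l\le0$. Integrating along segments gives
$$b(x+hy)\le b(x+hy_i)+4hr_h(x),\qquad b(x-hy)\ge b(x-hy_i)-4hr_h(x).$$
Therefore
$$\frac1h\int_{R_l}w_{ij}[b]\le\big((y_i+y_j)\cdot Da\big)^+(R_l+B_{3h})+8\int_{R_l}r_h .$$
The measure on the right is at most $H_{ij}(Da)$. Sum over $l$, let $h\to0$, and then let $\delta\to0$. The bound for every $h$ follows from the gradient estimate with $\xi_l=0$.

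(b) We have $\|a-a*\eta_{\varepsilon h}\|_1\le\varepsilon h|Da|(\mathbb R^d)$. Since the pair is finite, letting $\varepsilon\to0$ in (a) shows that any weak limit of $w_{ij}[a]/h$ has mass at most $\int H_{ij}(Da)$. Such a limit is nonnegative and dominates $(y+y')\cdot Da$ for all $y\in Y_i$, $y'\in Y_j$. It thus dominates $H_{ij}(Da)$, and so equals it.

(c) We have $0\le\rho\phi/h\le M$, and the supports lie in a fixed compact set. By (D1), along any sequence $h\to 0$,
$$\rho\phi/h\to\theta(a)\,\beta^{\mathbf Y}(\nabla a)\,\zeta\big(2H_0(\nabla a)/M\big)\quad\text{a.e.}$$
Apply dominated convergence twice.

(d) Fix $k$ and let $\omega$ be a weak limit of $\rho\phi/h$. Let $\Theta(v)=\int_0^v\theta$. Since $\Theta$ is nondecreasing, $\rho[\Theta(a)]=\int_S\theta(v)\,dv$. Since $\phi_k(v,v)=\theta(v)$, we get
$$\big|\rho\phi-\rho[\Theta(a)]\big|\le C_kw_{00}^2,\qquad 0\le\rho\phi\le\min(w_{00},k).$$
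Also $w_{00}\le\sum_{y\in Y_0}\big(|a(\cdot+hy)-a|+|a(\cdot-hy)-a|\big)$.

By (b) and (D3), the first inequality shows that $\omega-\beta^{\mathbf Y}(D\Theta(a))$ is concentrated on $J_a$. Thus $\omega=\theta(a)\beta^{\mathbf Y}(\tilde Da)$ off $J_a$. The second inequality and (D3) give
$$\omega(J_a)\le C_{\mathbf Y}\int_{J_a}\min(|a^+-a^-|,k)\,d\mathcal H^{d-1},$$
which tends to zero with $k$. ∎

### 5.3. The energy inequality

Fix $0\le s<t\le T$. Let $z$ be the entropy solution on $[s,t]$ with datum $u(s)*\eta_{\varepsilon h}$ and source $\bar g=g*\eta_{\varepsilon h}$, the convolution being in $x$. Then
$$\|z(\tau)-u(\tau)\|_1\le C\varepsilon h\qquad(s\le\tau\le t). \tag{5.6}$$

**Lemma 8.** If $A$ is large enough, then
$$E^{\mathbf K}(z(\tau))\le E^{\mathbf K}(z(s))+\mathcal R_h\quad\text{for a.e. }\tau\in(s,t).$$
Here $\mathcal R_h$ does not depend on $k$, and $\limsup_{h\to0}\mathcal R_h\le C(t-s)$ for every fixed $\varepsilon$.

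*Proof.* Form $P_i,Q_i,S,\rho,\phi$ from $z(\tau)$ and $\mathbf K$ at each time. Abbreviate $P=P_0$ and $Q=Q_0$. Let $\sigma(\tau,x)$ be the oscillation of $\bar g(\tau)$ on $B_{2h}(x)$. Lemma 5(a), applied to translates of $z$, gives
$$P_i\in\mathrm{Sub}(\bar g,\sigma),\qquad Q_i\in\mathrm{Super}(\bar g,\sigma).$$

**Step 1: the envelopes are BV.** The convex set $K=hK_i$ contains a ball $B_{3r}(y_0)$. Fix $x_0$ and cover $B_r(x_0)+K$ by finitely many balls $B_r(p_l)$. On $B_r(x_0)$, the function $P_i(\tau)$ is the maximum of the functions
$$x\mapsto\operatorname*{ess\,sup}_{(x+K)\cap B_r(p_l)}z(\tau),$$
where the empty set is given the value $-\|z\|_\infty$.

Suppose $|\xi-(p_l-x_0-y_0)|<r$, $x\in B_r(x_0)$ and $p\in(x+K)\cap B_r(p_l)$. Then $p-x-\xi\in K$. By convexity, $p\in x+\alpha\xi+K$ for $0\le\alpha\le1$.

So each of these bounded functions is monotone in an open set of directions. It is therefore BV, uniformly in $\tau$, and $D_xP_i$ is a measure. The distribution $\operatorname{Div}F(P_i)$ is a measure because it is at most $\bar g+\sigma$. Hence $P_i$ is BV in space-time. The same argument applies to $Q_i$.

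Let $J$ be the union of the four jump sets. Let $G$ be the set where $\rho$ has a positive approximate limit or two positive traces.

**Step 2: the envelopes are compressive on $G$.** We claim that
$$f''(v)\cdot D_xP\le0\quad\text{and}\quad f''(v)\cdot D_xQ\le0\quad\text{on }G,\text{ for all }v\in\bar I. \tag{5.7}$$
Put $\xi=-f''(v)$. If $y\in K_0\setminus K_1$, then $y+c\in\Sigma$, so $(y+c)\cdot\xi$ has a positive lower bound by (5.1). Hence $(K_0\setminus K_1)-r\xi\subset K_0$ for all small $r>0$. For these $r$ and a.e. $(\tau,x)$,
$$P(\tau,x)\le P_1(\tau,x)\vee P(\tau,x+hr\xi),\qquad Q(\tau,x)\ge Q_1(\tau,x)\wedge Q(\tau,x-hr\xi).$$

On almost every line parallel to $(0,\xi)$, each point of $G$ has a neighbourhood in which $P>P_1$ and $Q<Q_1$ a.e. The displayed inequalities, for rational $r$, show that $P$ and $Q$ are nondecreasing there. Slicing gives (5.7). By continuity in $v$, the exceptional null set for the densities can be chosen independent of $v$.

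**Step 3: the flux of $\rho$.** Define
$$X_{ij}=F(P_i\vee Q_j)-F(Q_j),\qquad X=\sum(-1)^{i+j}X_{ij}=\int_SF'(v)\,dv.$$
Their time components are $w_{ij}$ and $\rho$. By Lemma 5(b), $m_{ij}=2\sigma-\operatorname{Div}X_{ij}$ is nonnegative. With $m=\sum m_{ij}$, we have $|\operatorname{Div}X|\le m$. The measures
$$m_P=\bar g+\sigma-\operatorname{Div}F(P),\qquad m_Q=\operatorname{Div}F(Q)-\bar g+\sigma$$
are nonnegative, and $m_P+m_Q=m_{00}\le m$. In the next two steps we prove
$$\operatorname{Div}(\phi X)\le Cm+C\rho. \tag{5.8}$$

**Step 4: (5.8) off $J$.** Here
$$\operatorname{Div}(\phi X)=\phi\operatorname{Div}X+\partial_P\phi_k\,X\cdot\tilde DP+\partial_Q\phi_k\,X\cdot\tilde DQ.$$
The last two terms vanish unless $\rho>0$ and $\phi>0$. In that case $S\subset[Q,P]\subset I$, and (5.7) gives
$$X\cdot\tilde DP=\rho F'(P)\cdot\tilde DP-\Big(\int_S\int_v^Pf''(v')\,dv'dv\Big)\cdot\tilde D_xP\ge\rho(\bar g-m_P),$$
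$$X\cdot\tilde DQ=\rho F'(Q)\cdot\tilde DQ+\Big(\int_S\int_Q^vf''(v')\,dv'dv\Big)\cdot\tilde D_xQ\le\rho(\bar g+m_Q).$$
Now (5.8) follows from (5.2), $\rho\le k$ and $|\bar g|\le\|g\|_\infty$.

**Step 5: (5.8) on $J$.** Let $\mu$ be the $\mathcal H^d$-density of $m$, and put $j^\pm=X^\pm\cdot n=\int_{S^\pm}q'$. By Step 3,
$$|j^+-j^-|\le\mu,\qquad q(P^-)-q(P^+)\le\mu,\qquad q(Q^+)-q(Q^-)\le\mu.$$
Orient $n$ so that $\phi^-\ge\phi^+$. The density of $\operatorname{Div}(\phi X)$ is
$$\phi^+j^+-\phi^-j^-\le\mu-(\phi^--\phi^+)j^-.$$
If $\rho^+=0$ or $\rho^-=0$, then $|j^-|\le\mu$ and we are done. So we may assume that the point is in $G$, that $j^-<0$, and that $\phi^->0$. Then $[Q^-,P^-]\subset I$ and $\rho^-\le k$.

Put $\bar P=P^+\wedge\sup I$ and $\bar Q=Q^+\vee\inf I$. Since $\phi^+=\phi_k(\bar P,\bar Q)$, (5.2) gives
$$\phi^--\phi^+\le\frac Ck\big[(\bar P-P^-)^++(Q^--\bar Q)^+\big]. \tag{5.9}$$

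If $\bar P>P^-$, then $q$ is concave on $\bar I$ by (5.7), and $q(\bar P)\ge q(P^+)$ by (2.1). Thus, for $v\in S^-$,
$$q'(v)(\bar P-P^-)\ge q(\bar P)-q(P^-)\ge-\mu.$$
If $\bar Q<Q^-$, then $q$ is convex on $\bar I$ by (5.7), and $q(\bar Q)\le q(Q^+)$ by (2.1). Thus, for $v\in S^-$,
$$q'(v)(Q^--\bar Q)\ge q(Q^-)-q(\bar Q)\ge-\mu.$$
Integrate these inequalities over $S^-$, which has length at most $k$. With (5.9) we get $-(\phi^--\phi^+)j^-\le C\mu$. This completes the proof of (5.8).

**Step 6: integration.** For $A\ge C$, (5.8) gives
$$\operatorname{Div}\Big(\phi X+A\sum X_{ij}\Big)\le8A\sigma+Cw_{00}.$$
The datum $z(s)$ is Lipschitz and $\bar g$ is bounded. By local comparison, $z(\tau)\to z(s)$ uniformly as $\tau\downarrow s$, and so do the envelopes. Integrating, we obtain the asserted inequality with
$$\mathcal R_h=\frac1h\int_s^t\!\!\int(8A\sigma+Cw_{00})\,dx\,d\tau.$$

Apply Lemma 7(a) to $g(\tau)$ with $Y_0=Y_1=B_2$. Its uniform bound allows the reverse Fatou lemma, which gives $\limsup_h h^{-1}\int_s^t\!\int\sigma\le C(t-s)$.

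Next, $\operatorname{Div}X_{00}\le2\sigma$ gives $\int w_{00}(\tau)\le\int w_{00}(s)+2\int_s^t\!\int\sigma$ for a.e. $\tau$. Finally, $\limsup_h h^{-1}\int w_{00}(s)\le C$ by Lemma 7(a). Hence $\limsup_h\mathcal R_h\le C(t-s)$. ∎

### 5.4. Two monotone functions

**Proposition 9.** For a suitable $C$, both of the following functions are nonincreasing on $[0,T]$:
$$\Phi_a(t)=\int\theta(u(t))\,\beta^{\mathbf K}(\nabla u(t))\,dx+A\int H^{\mathbf K}(Du(t))-Ct,$$
$$\Phi_d(t)=\int\theta(u(t))\,\beta^{\mathbf K}(\tilde Du(t))+A\int H^{\mathbf K}(Du(t))-Ct.$$

*Proof.* Fix $s<t$ and a finite pair $\mathbf Y$ with $Y_i\subset K_i$. By (5.5), $E^{\mathbf Y}(z(\tau))$ is continuous in $\tau$. Lemma 8 and (5.4) therefore give
$$E^{\mathbf Y}(z(t))\le E^{\mathbf Y}(z(s))+2A\big[V^{\mathbf K}(z(s))-V^{\mathbf Y}(z(s))\big]+\mathcal R_h.$$
By (5.5) and (5.6),
$$E^{\mathbf Y}(u(t))-E^{\mathbf Y}(u(s))\le2A\big[V^{\mathbf K}(z(s))-V^{\mathbf Y}(u(s))\big]+\mathcal R_h+C_{\mathbf Y}\varepsilon .$$
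The left side does not depend on $\varepsilon$, and the right side does not depend on $k$. Let $h\to0$ using Lemma 7(a,b), and then let $\varepsilon\to0$. For any choice of $k=k(h)$ we get
$$\limsup_{h\to0}\big[E^{\mathbf Y}(u(t))-E^{\mathbf Y}(u(s))\big]\le2A\int(H^{\mathbf K}-H^{\mathbf Y})(Du(s))+C(t-s).$$

For $\Phi_a$, take $k=Mh$, let $M\to\infty$, and use Lemma 7(b,c). For $\Phi_d$, take $k$ constant, let $k\to0$, and use Lemma 7(b,d).

Finally let $Y_i$ become dense in $K_i$. Then $H^{\mathbf Y}\to H^{\mathbf K}$ and $\beta^{\mathbf Y}\to\beta^{\mathbf K}$ uniformly on the unit sphere, and both claims follow. ∎

### 5.5. End of the proof of Theorem 1

We have
$$\Phi_d(t)-\Phi_a(t)=\int\theta(u(t))\,\beta^{\mathbf K}(D^cu(t)). \tag{5.10}$$
By (5.1) and (5.3), $\theta(v)\beta^{\mathbf K}(\nu)>0$ implies $f''(v)\cdot\nu<0$. Theorem 2 and slicing give $f''(u(t))\cdot D^cu(t)=0$ for a.e. $t$. Hence $\Phi_d=\Phi_a$ almost everywhere. Both functions are monotone, so they agree at all common continuity points. Thus (5.10) vanishes outside a countable set.

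Apply this to the countably many triples $(e,\kappa,I)$ satisfying (5.1) with $\kappa$ and the endpoints of $I$ rational, and with $e$ in a countable dense subset of the sphere. Whenever $|\nu|=1$ and $f''(v)\cdot\nu<0$, one of these triples has $\theta(v)\beta^{\mathbf K}(\nu)>0$, by (5.3).

Therefore $f''(u(t))\cdot D^cu(t)\ge0$ outside a countable set of times. Proposition 6 gives the opposite inequality outside a countable set. ∎

## 6. Proof of Theorem 3

We construct the level curves $y=\gamma(x,v)$ of the datum by elementary convex integration. Put
$$O=(0,1)^2,\qquad\Delta=\{p\in\mathbb R^2:|p_1|\le2p_2,\ p_2\le2\},\qquad p[\gamma]=(\partial_x\gamma-v,\ \partial_v\gamma).$$

**Claim.** There is a Lipschitz function $\gamma$ on $\mathbb R\times[0,1]$ such that $p[\gamma]\in\Delta$ a.e. and $\partial_v\gamma=0$ on a set of positive measure.

Start with $\gamma_0=v$. Suppose that $\gamma_n$ is smooth and $p[\gamma_n]\in\operatorname{int}\Delta$ on $\bar O$. Put
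$$\mathcal E_n=\int_O\big(\partial_v\gamma_n\,(2-\partial_v\gamma_n)\big)^2>0.$$
Divide $O$ into small squares. On each square, let $\bar p$ be the value of $p[\gamma_n]$ at the centre. Take a smooth cutoff $0\le\chi\le1$, compactly supported in the square, with $\int\chi^2$ at least half its area. Define
$$\psi_n=\frac{2-\bar p_2}{4L}\,\chi\,\sin\big(L\,\bar p\cdot(x,v)\big),\qquad\gamma_{n+1}=\gamma_n+\psi_n.$$

The points $\big(1+r(2-p_2)/4\big)p$, with $|r|\le1$ and $p\in p[\gamma_n](\bar O)$, form a compact subset of $\operatorname{int}\Delta$. Also $\nabla\psi_n\rightharpoonup0$ as $L\to\infty$. Choosing first the squares small and then $L$ large, we obtain $p[\gamma_{n+1}]\in\operatorname{int}\Delta$ and
$$\|\psi_n\|_\infty\le2^{-n},\qquad\int(\partial_v\psi_n)^2\ge\frac{\mathcal E_n}{100},\qquad\Big|\int\partial_v\psi_n\,\partial_v\psi_l\Big|\le4^{-n}\quad(l<n).$$

The partial sums of $\sum\partial_v\psi_n$ are bounded by 1 in absolute value. By the almost orthogonality, $\sum\|\partial_v\psi_n\|_2^2<\infty$ and the series converges in $L^2$. In particular $\mathcal E_n\to0$.

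The uniform limit $\gamma$ satisfies $p[\gamma]\in\Delta$ by convexity, and $\partial_v\gamma\in\{0,2\}$ a.e. in $O$. Since $\partial_v\gamma$ has mean 1 on $O$, it vanishes on half of $O$. This proves the claim.

For $0\le t\le\frac14$ put
$$\Gamma(t,x,v)=\gamma(x-tv,v)+tv^2/2.$$
With $p=p[\gamma](x-tv,v)$, we have $\Gamma_x-v=p_1$ and $\Gamma_v=p_2-tp_1$ a.e. Hence, for each $t$,
$$|\Gamma_x-v|\le4\Gamma_v\ \text{ a.e.},\qquad\Gamma_v=0\ \text{ on a set of positive measure}. \tag{6.1}$$
Integrating the inequality along the path $(x,v)\to(x-h/4,v+h)\to(x,v+2h)$ gives
$$\Gamma(t,x,v+2h)-\Gamma(t,x,v)\ge h^2/4,$$
first for a.e. starting point and then for all by continuity. So $\Gamma$ is strictly increasing in $v$, and
$$u(t,x,y)=\big|\{v\in(0,1):\Gamma(t,x,v)<y\}\big|$$
is continuous. Its superlevel sets $\{u>v\}=\{y>\Gamma(t,x,v)\}$, $0<v<1$, are uniformly Lipschitz epigraphs. By the coarea formula, each $u(t)$ is locally BV.

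The function $1_{\{u>v\}}$ is transported with velocity $(v,v^2/2)=f'(v)$. Multiplying this transport equation by the derivative of an entropy and integrating in $v$ shows that every entropy is conserved. Thus $u$ is an entropy solution.

Fix $t$. By (6.1), for a set of $x$ of positive measure, $\Gamma(t,x,\cdot)$ maps a set of positive measure to a null set. Its inverse $u(t,x,\cdot)$ is then continuous but not absolutely continuous. By slicing, $D_y^cu(t)\ne0$. Since $f'''=(0,1)$ and the first component of $f'(u)$ is $u$, the theorem follows. ∎

## 7. Proof of Theorem 4

Alberti's theorem [A] states that the polar of the singular part of the derivative of a BV map has rank one. Thus, in space-time, $D^cu=\xi\otimes n\,|D^cu|$ with unit vectors $\xi$ and $n$.

The equation gives $(n_t\,\mathrm{Id}+n_xDf(u))\xi=0$. So $n_x\ne0$ and $\xi$ is an eigenvector of $Df(u)$. Hence $|D^cu|$ is concentrated on the disjoint sets $E_i=\{\xi\parallel r_i(u)\}$. The measure $|l_i(u)\cdot D_x^cu|$ has the same null sets as $\mu_i=|D^cu|\llcorner E_i$.

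By (1.1) and slicing, $\pi_i^1(u)=0$ $\mu_i$-a.e. Suppose that $\pi_i^k(u)=0$ $\mu_i$-a.e. By locality and the chain rule,
$$0=D^c\big(\pi_i^k(u)\big)\llcorner E_i=\big(\nabla\pi_i^k(u)\cdot\xi\big)\,n\,\mu_i .$$
Since $\xi\parallel r_i(u)$ on $E_i$, this gives $\pi_i^{k+1}(u)=0$ $\mu_i$-a.e. The first assertion follows by induction.

Now let $f$ be analytic, and choose $r_i$ locally analytic. If $D^cu\ne0$, then for some $i$ all the $\pi_i^k$ vanish at a common state. By analyticity, $\lambda_i$ is constant on the integral curve of $r_i$ through that state.

Conversely, suppose that $\lambda_i\equiv\lambda$ on an arc $R(\cdot)$ of such a curve. For every smooth monotone $c$ with small range, $R(c(x-\lambda t))$ is a classical solution, hence the vanishing viscosity solution. By $L^1$-continuity of the vanishing viscosity semigroup [BB], the same holds when $c$ is a small multiple of the Cantor function. That solution is not in $SBV_{\rm loc}$. ∎
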